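\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\cc}{\mathbb C}
\newcommand{\zz}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\calo}{\mathcal O}
\newcommand{\cale}{\mathcal E}
\newcommand{\cala}{\mathcal A}
\newcommand{\calh}{\mathcal H}
\newcommand{\calr}{\mathcal R}
\newcommand{\sH}{\mathsf H}
\newcommand{\sX}{\mathsf X}
\newcommand{\vp}{\varpi}
\newcommand{\lam}{\lambda}
\newcommand{\bfun}{\mathbf 1}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Herm}{Herm}
\DeclareMathOperator{\Orb}{Orb}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\vol}{vol}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
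\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}

\title[Twisted unitary Friedberg--Jacquet periods]{Central $L$-values and twisted unitary Friedberg--Jacquet periods}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E/F$ be a quadratic extension of number fields split at the archimedean places, and let $\pi$ be a cuspidal representation of $\GL_{2n}$ of symplectic type with cuspidal base change. We prove that a cusp form on $U(n,n)$ with the same base change and a non-zero period over $\GL_n(E)$ exists if and only if $L(\frac12,\pi)$ or $L(\frac12,\pi\otimes\eta_{E/F})$ is non-zero. This criterion was conjectured by Leslie, Xiao and Zhang, and we impose no condition at any finite place. In the absence of ramification at the non-split places, we prove an exact formula for these periods.
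\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
In this paper, we relate the periods of cusp forms on a quasi-split unitary group along its Siegel Levi subgroup to central values of standard $L$-functions. The results are Theorems \ref{Thm: main} and \ref{Thm: formula} below. We first recall where the problem comes from.

\subsection{Global motivation}
Friedberg and Jacquet \cite{FJ} proved that a cuspidal representation $\pi$ of $\GL_{2n}$ has a non-zero period over $\GL_n\times\GL_n$ exactly when $L(\frac12,\pi)\neq0$ and $\pi$ is of \emph{symplectic type}, meaning that $L(s,\pi,\wedge^2)$ has a pole at $s=1$. A quadratic extension $E/F$ gives two unitary forms of this symmetric pair,
\[
U(n)\times U(n)\subset U(2n)\qquad\text{and}\qquad \Res_{E/F}\GL_n\subset U(n,n).
\]
Neither relative trace formula is stable. Leslie developed relative endoscopy to overcome this, and proved the endoscopic fundamental lemma for the first pair in \cite{Les}. Hameister and Leslie \cite{HL} recently proved it for the second pair, whose periods are called \textbf{twisted unitary Friedberg--Jacquet periods}.

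The aim of this program is a generalization of Waldspurger's theorem, formulated by Leslie, Xiao and Zhang \cite[Conjecture 1.1]{LXZ1}. For the first pair, the non-vanishing of the $L$-value can be deduced from that of the period by other methods \cite{PWZ,CG}. The prediction for the second pair is of a different nature, since it involves two $L$-values and asks only that one of them be non-zero. It is proved in \cite{LXZ1,LXZ2} under the following assumptions: $E/F$ is everywhere unramified and splits at the archimedean places and at small primes, while $\pi$ is unramified at all non-split places, supercuspidal at one split place and relatively elliptic at another.

\subsection{The main results}
Let $E/F$ be a quadratic extension of number fields with quadratic character $\eta$, and set $\A=\A_F$. Let $G=U(n,n)$ and let $M=\Res_{E/F}\GL_n$ be its Siegel Levi subgroup. For a cusp form $\varphi$ on $G(\A)$, set
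\[
Z(\varphi,t)=\int_{M(F)\backslash M(\A)}\varphi(m)|m|^t\,dm,\qquad |m|=|\det m|_{E}.
\]
Throughout, we assume that \emph{every archimedean place of $F$ splits in $E$}. We fix a cuspidal automorphic representation $\pi$ of $\GL_{2n}(\A)$ of symplectic type whose base change $\Pi$ to $E$ is cuspidal.

\begin{Thm}\label{Thm: main}
The following are equivalent:
\begin{enumerate}
\item $L(\frac12,\pi)\neq0$ or $L(\frac12,\pi\otimes\eta)\neq0$;
\item there is a cuspidal automorphic representation $\sigma$ of $G(\A)$ with base change $\Pi$ such that $Z(\varphi,0)\neq0$ for some $\varphi\in\sigma$.
\end{enumerate}
\end{Thm}

Thus all the conditions of \cite{LXZ2} at finite places are removed. The archimedean assumption, which is also made there for these periods, is empty if $F$ is totally imaginary.

Our second result computes the periods. For $f\in C_c^\infty(G(\A))$, define the relative character
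\[
J_\Pi(f;t_1,t_2)=\sum_\varphi Z(R(f)\varphi,t_1)\,Z(\overline\varphi,t_2),
\]
where $\varphi$ runs over an orthonormal basis of the cusp forms with base change $\Pi$. Define $Z'$ and $J'_\pi$ in the same way for $\pi$ and the subgroup $\GL_n\times\GL_n$, working modulo the center and with the character $|\det g_1/\det g_2|^t$. Call a place $v$ \emph{good} if it is inert in $E$, has odd residue characteristic, and $\pi_v$ is unramified. For a sufficiently large finite set of places $S$, put
\begin{equation}\label{eqn: rho}
\rho(t)=\frac{L^S(\frac12+t,\pi\otimes\eta)}{L^S(\frac12+t,\pi)},\qquad
r=\frac{\vol(F^\times\backslash\A^1)}{n}\cdot\frac{L^S(1,\pi,\wedge^2\otimes\eta)}{\Res_{s=1}L^S(s,\pi,\wedge^2)}.
\end{equation}
These depend only on the non-split places of $S$.

\begin{Thm}\label{Thm: formula}
Suppose that every non-split place is good, and let $S$ consist of split places. Let $f$ and $f'$ be test functions on $G(\A)$ and $\GL_{2n}(\A)$ which agree at $S$ and are the unit spherical functions elsewhere. With the measures of Section \ref{Section: prelim},
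\[
J_\Pi(f;t_1,t_2)=r\,\bigl(1+\rho(t_1)\bigr)\bigl(1+\rho(t_2)\bigr)\,J'_\pi(f';t_1,t_2).
\]
\end{Thm}

The right-hand side has a known Euler product (see \eqref{eqn: Euler}). At $t_1=t_2=0$, the theorem therefore says that the square of the period equals
\[
\Bigl(L^S(\tfrac12,\pi)+L^S(\tfrac12,\pi\otimes\eta)\Bigr)^2\,\frac{L^S(1,\pi,\wedge^2\otimes\eta)}{L^S(1,\pi,\Sym^2)},
\]
times the local relative characters of linear periods at $S$ and a constant independent of $\pi$. We know of no earlier exact formula for either unitary pair in arbitrary rank.

\begin{Rem}
We treat only the quasi-split group, and we do not treat real places that become complex in $E$. We use Mok's classification \cite{Mok} for the existence of base change and its compatibility with the split places.
\end{Rem}

\subsection{Outline of the proof}
We do not stabilize the relative trace formula. Instead, we insert the theta series
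\[
\theta_\Phi(a)=\sum_{u\in E^n}\Phi(a^{-1}u)
\]
into one of its two periods. This makes the regular stabilizers trivial, so that neither $\kappa$-orbital integrals nor non-elliptic terms appear. After a Fourier expansion, the orbits are those of Jacquet and Rallis. When $\Phi$ is dilated, $\theta_\Phi$ becomes constant and the unitary period reappears. On $\GL_{2n}$, the same limit produces two Bump--Friedberg integrals, which account for the two $L$-values.

Part \ref{Part 1} supplies two local ingredients. The first is a Jacquet--Rallis fundamental lemma for \emph{pairs} of arbitrary spherical functions on the space of Hermitian matrices (Proposition \ref{Prop: two variable}). It extends \cite[Proposition 1.4]{Les}, which concerns one function in a rank one submodule, and its proof is local. The second is a test function supported on regular orbits that detects any generic representation (Lemma \ref{Lem: Howe}). This replaces the supercuspidality and ellipticity assumptions. In Part \ref{Part 2}, we compare the trace formulas, isolating $\Pi$ with the multipliers of \cite{BPLZZ}.

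Several ideas are borrowed. The passage between Jacquet--Rallis integrals and endoscopy is due to Xiao \cite{Xiao}, and is central to \cite{Les}. The Bump--Friedberg integral was brought into this problem in \cite{LXZ2}, and \cite{LXZ1} proves a two-variable fundamental lemma for the corresponding mirabolic orbital integrals. Jacquet, and later Beuzart-Plessis \cite{BP1}, proved fundamental lemmas by means of Fourier transforms; Mao and Wan \cite{MW} use them to reprove Offen's theorem \cite{Off} for a full spherical module. The vectors of Section \ref{Section: Howe} go back to Howe and Rodier \cite{Rod}.

\subsection{Preliminaries}\label{Section: prelim}
We treat the two sides together. Let $\cale$ be $E$ or $F\times F$, and add a prime to objects attached to $F\times F$ when the distinction matters. Write $a^*={}^t\overline a$ for a matrix over $\cale$. Let $\sH$ be the space of Hermitian $n\times n$ matrices, and $\sX\subset\sH$ the invertible ones. Let $G$ be the unitary group of $\left(\begin{smallmatrix}&1\\-1&\end{smallmatrix}\right)$. Its subgroups $M,N,\overline N$ consist of the elements
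\[
m(a)=\begin{pmatrix}a&\\&(a^*)^{-1}\end{pmatrix},\qquad n(b)=\begin{pmatrix}1&b\\&1\end{pmatrix},\qquad \overline n(C)=\begin{pmatrix}1&\\C&1\end{pmatrix},
\]
with $a\in\GL_n(\cale)$ and $b,C\in\sH$. We identify $a$ with $m(a)$, and set $|a|=|\det(a^*a)|$. The first projection identifies $G'$ with $\GL_{2n}$ and $\sH'$ with $\mathfrak{gl}_n$, and then
\[
m(a_1,a_2)=\diag(g_1,g_2),\qquad g_1=a_1,\quad g_2={}^ta_2^{-1}.
\]
At a split place, we identify the primed and unprimed objects.

Fix a non-trivial character $\psi$ of $F\backslash\A$ with conductor $\calo_v$ at every non-split place. It exists because the class of the different is a square, and so contains a split prime. Vector groups carry self-dual measures. On the other adelic groups we use products of local measures which agree at split places, and which give the integral points volume $1$ at all good places and at almost all split places. The volume in \eqref{eqn: rho} is computed with the measure used on the center of $G'(\A)$.

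\part{Local theory}\label{Part 1}
In this part, $F$ is a non-archimedean local field of characteristic zero, with ring of integers $\calo$, uniformizer $\vp$ and residue field of order $q$. The character $\psi$ has conductor $\calo$. In Sections \ref{Section: orbits} and \ref{Section: FL}, $E$ is a field.

\section{Orbital integrals and transfer}\label{Section: orbits}
\subsection{Orbits}
The group $M$ acts on triples $p=(B,C,u)\in\sX\times\sX\times\cale^n$ by
\[
p\cdot a=(a^*Ba,\ a^*Ca,\ a^{-1}u).
\]
Set $A=B^{-1}C$ and $\mu_j=u^*BA^ju$. The \emph{invariants} of $p$ are the characteristic polynomial of $A$ and $\mu_0,\dots,\mu_{n-1}$; they determine all the $\mu_j$. We call $p$ \emph{regular} if $\det(\mu_{i+j})_{0\le i,j<n}\neq0$. The regular triples form a variety $\calr$, and their invariants form an open subvariety $\cala$ of affine $2n$-space which does not depend on $\cale$.

Let $k(p)$ be the matrix with columns $u,Au,\dots,A^{n-1}u$, so that $k(p\cdot a)=a^{-1}k(p)$. Over any field, $k$ and the invariants define an isomorphism
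\begin{equation}\label{eqn: section}
\calr\xrightarrow{\ \sim\ }M\times\cala.
\end{equation}
Indeed, $k(p)$ is invertible for regular $p$. Moreover, $k(p)=1$ exactly when $u$ is the first basis vector and $A$ is a companion matrix, and then $B=(\mu_{i+j})$.

For $\cale=E$, set $\omega=1$ and $\chi=1$. For $\cale=F\times F$, set
\[
\omega(p)=\eta(\det k(p)_1)\,\eta(\det B)^{n-1},\qquad \chi(a)=\eta(\det a_1)^n\,\eta(\det a_2)^{n-1}.
\]
Then $\omega(p\cdot a)=\omega(p)\chi(a)$. For regular $p$, define
\[
\Orb_s(\Xi,p)=\int_{M(F)}(\omega\,\Xi)(p\cdot a)\,|\det(a^*Ba)|^s\,da .
\]
Our functions $\Xi$ will be locally constant, and compactly supported once $\val\det B$ and $\val\det C$ are fixed. Let $\Xi_d$ be the restriction of $\Xi$ to the set where $\val\det B=d$. Its orbital integrals converge, and are locally constant in $p$.

\begin{Def}
We say that $\Xi$ and $\Xi'$ \textbf{match} if $\Orb_0(\Xi_d,p)=\Orb_0(\Xi'_d,p')$ for all $d\in\zz$ and all regular $p,p'$ with the same invariants.
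\end{Def}

Matching functions have the same $\Orb_s$ whenever these converge absolutely. Since $\det A$ is an invariant, we could equally have used the grading by $\val\det C$.

\subsection{Jacquet--Rallis transfer}
Recall the comparison between $\Herm(V)\times V$, for the two Hermitian spaces $V$ of dimension $n$, and $\mathfrak{gl}_n(F)\times F^n\times F_n$. The groups acting are $U(V)$ and $\GL_n(F)$, and orbits correspond through the invariants above. The linear orbital integrals are twisted by $\eta\circ\det$, with transfer factor $\eta(\det(u,Au,\dots,A^{n-1}u))$. We use three theorems.
\begin{enumerate}
\item[(JR1)] Every pair of test functions $(\phi_V)_V$ has a transfer $\phi'$ \cite{Zha}.
\item[(JR2)] Suppose that $E/F$ is unramified. If $\phi'$ is a transfer of $(\phi_V)$, then $\widehat{\phi'}$ is a transfer of $(\eta(\operatorname{disc}V)^{n-1}\widehat{\phi_V})$. Here the hat is the Fourier transform in the variable $A$ for $\psi(\tr AA')$. See \cite[Theorem 4.17]{Zha}, and \cite[\S3.4]{Cha} for the constant.
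\item[(JR3)] Suppose that $E/F$ is unramified and $q$ is odd. The characteristic function of the integral points of the linear space is a transfer of that of the split Hermitian space, paired with $0$ on the other space \cite{Yun,BP1}.
\end{enumerate}

These apply to our integrals by \emph{contraction}. Fix $B_0\in\sX(F)$ with $\val\det B_0=d$, and let $V=(E^n,B_0)$. Suppose that $\Xi_d\in C_c^\infty(\sX\times\sH\times E^n)$. Integrate
\[
(A,u)\longmapsto\Xi_d\bigl((B_0,B_0A,u)\cdot a\bigr)
\]
over $a\in U(V)\backslash\{|a|=1\}$, using a locally continuous section. This gives a test function on $\Herm(V)\times V$ with the same orbital integrals. On the linear side, the contraction is
\[
(A,u_1,u^\vee)\longmapsto\int\eta(\det B)^{n-1}\,\Xi'_d\bigl(B,BA,(u_1,{}^t(u^\vee B^{-1}))\bigr)\,d^\times B,
\]
and every test function on $\mathfrak{gl}_n(F)\times F^n\times F_n$ is obtained in this way.

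\begin{Lem}\label{Lem: transfer}
\begin{enumerate}
\item Every $\Xi\in C_c^\infty(\sX\times\sH\times E^n)$ matches a function $\Xi'\in C_c^\infty(\sX'\times\sH'\times(F\times F)^n)$.
\item Given $s\in\cc$ and $\Xi'\in C_c^\infty(\calr'(F))$, there is $\Xi\in C_c^\infty(\calr(F))$ with the same $\Orb_s$.
\end{enumerate}
\end{Lem}
\begin{proof}
For (1), contract each $\Xi_d$, apply (JR1), and lift the result to a function supported where $\val\det B=d$. Part (2) is immediate from \eqref{eqn: section}.
\end{proof}

\subsection{Test functions on the group}
Fix $t_1\in\cc$. For a test function $f$ on $G(F)$ and $C\in\sX(F)$, define
\begin{equation}\label{eqn: Psi}
f^{\flat}(g)=\int_{M(F)}f(m^{-1}g)|m|^{t_1}dm,\qquad
\Psi_f(B,C)=\int_{\sH(F)}f^\flat\bigl(\overline n(C)n(b)\bigr)\,\psi(\tr Bb)\,db .
\end{equation}
If $f$ is supported in the open set $\Omega=M\overline NN$, then $\Psi_f$ extends to an element of $C_c^\infty(\sH\times\sH)$, and every such element arises. So the functions in Lemma \ref{Lem: transfer} are finite sums of functions $\Psi_f\otimes\Phi$.

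\section{The fundamental lemma}\label{Section: FL}
Assume that $E/F$ is unramified and $q$ is odd. Let $\Phi_0$ be the characteristic function of $\calo_\cale^n$. The goal of this section is the following statement.

\begin{Thm}\label{Thm: FL}
Let $f$ and $f'$ be the characteristic functions of $G(\calo)$ and $G'(\calo)$. For every $t_1$, the functions $\Psi_f\otimes\Phi_0$ and $\Psi_{f'}\otimes\Phi_0'$ match.
\end{Thm}

\subsection{Spherical transforms}
Let $\calh$ be the space of $\GL_n(\calo_\cale)$-invariant functions in $C_c^\infty(\sX(F))$, graded by $\val\det$. It has a basis $\bfun_\lam$, indexed by the orbits of $\vp^\lam$ for $\lam_1\ge\dots\ge\lam_n$. Put $\tau=-q^{-1}$ if $\cale=E$, and $\tau=q^{-1}$ if $\cale=F\times F$. Define
\[
\mathcal S(\bfun_\lam)=\tau^{\sum_i(i-1)\lam_i}P_\lam(z_1,\dots,z_n;\tau),
\]
where $P_\lam$ is the Hall--Littlewood polynomial. This is a graded isomorphism from $\calh$ onto the symmetric Laurent polynomials. Up to a rescaling of $z$, it is Hironaka's transform \cite{Hir99} in the first case, and the Satake isomorphism of algebras \cite{Mac} in the second. We extend it degree by degree to functions whose homogeneous components lie in $\calh$.

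Write $\phi^\vee(y)=\phi(y^{-1})$, and let $\widehat\phi$ be the Fourier transform on $\sH$. For $\phi\in\calh$, we have
\begin{gather}
\mathcal S(\phi^\vee)(z)=\mathcal S(\phi)(\tau^{1-n}z^{-1}),\label{eqn: inversion}\\
\mathcal S(\widehat\phi)(z)=\gamma(z)\,\mathcal S(\phi)(q^{-1}z^{-1}),\qquad \gamma(z)=\prod_{j=1}^n\frac{1-q^{-1}z_j^{-1}}{1-z_j},\label{eqn: Fourier}
\end{gather}
where $\gamma$ is expanded in increasing powers of $z$. The first identity follows from the definition. The second is the Godement--Jacquet functional equation for $F\times F$, and Hironaka's functional equation \cite{Hir98} for $E$. The latter also follows from the former, since Kloosterman transfer is given by these transforms \cite{Off} and commutes with the Fourier transform \cite{Jac}; see also \cite{MW}.

Define $\phi\mapsto\phi'$ from $\calh$ to $\calh'$ by $\mathcal S'(\phi')=\mathcal S(\phi)$. Then
\begin{equation}\label{eqn: commute}
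(\widehat\phi\,)'=\widehat{\phi'},\qquad (\phi^\vee)'=\eta(\det)^{n-1}(\phi')^\vee .
\end{equation}

Let $-h(y)$ be the least valuation of an $n\times n$ minor of the matrix $(1\ y)$. Thus $h(\vp^\lam)=\sum_i\max(0,-\lam_i)$. Let $H_X(y)=X^{h(y)}$. This is a power series in $X$ with coefficients in $C_c^\infty(\sH)$.

\begin{Lem}\label{Lem: sections}
Let $\epsilon=(-1)^{n-1}$. There is $c(X)\in1+X\cc[[X]]$ such that $\phi\mapsto\phi'$ sends $H_X$ to $c(X)H_{\epsilon X}$.
\end{Lem}
\begin{proof}
We claim that
\begin{equation}\label{eqn: generating}
\mathcal S(H_X)=\frac{\prod_{i=0}^{n-1}(1-\tau^{-i}X)}{\prod_j(1-z_j)(1-\tau^{1-n}Xz_j^{-1})}.
\end{equation}
Suppose that $\cale=F\times F$. The characteristic function $\phi_0$ of $\mathfrak{gl}_n(\calo)$ has transform $\prod_j(1-z_j)^{-1}$. The convolution of $\phi_0$ with $(\phi_0X^{\val\det})^\vee$, evaluated at $y$, counts the sublattices of $\calo^n\cap y^{-1}\calo^n$ by their index in $\calo^n$. It therefore equals $H_X(y)\prod_{i=0}^{n-1}(1-q^iX)^{-1}$. This proves \eqref{eqn: generating} for $\tau=q^{-1}$. For each degree in $X$ and in $z$, it is an identity of Laurent polynomials in $\tau$, valid for infinitely many $\tau$. So it also holds for $\tau=-q^{-1}$, and the lemma follows.
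\end{proof}

\subsection{Pairs of spherical functions}
It is convenient to allow inverse variables. Let $e_1,e_2\in\{\pm1\}$. We say that functions $\Xi(y_1,y_2,u)$ and $\Xi'(y_1,y_2,u)$ \emph{match in type $(e_1,e_2)$} if
\[
\Xi\qquad\text{and}\qquad\prod_{i:\,e_i=-1}\eta(\det y_i)^{n-1}\cdot\Xi'
\]
match as functions of $(B,C,u)$, where $y_1=B^{e_1}$ and $y_2=C^{e_2}$.

\begin{Lem}\label{Lem: moves}
Suppose that $\Xi$ and $\Xi'$ match in type $(e_1,e_2)$.
\begin{enumerate}
\item After exchanging $y_1$ and $y_2$, they match in type $(e_2,e_1)$.
\item Suppose that their components with fixed $\val\det y_1$ lie in $C_c^\infty(\sX\times\sH\times\cale^n)$. Then their Fourier transforms in $y_2$ match in type $(e_1,-e_2)$.
\item Suppose that $e_1=e_2=-1$ and that the functions lie in $C_c^\infty(\sH\times\sH\times\cale^n)$. Then they also match in type $(-1,-1)$ as functions of $(y_1-y_2,y_2,u)$.
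\end{enumerate}
\end{Lem}
\begin{proof}
Replacing $A$ by $A^{-1}$ multiplies $\det k(p)_1$ by $\pm(\det A)^{1-n}$, and $\eta(-1)=1$. Hence $\omega$ is symmetric in $B$ and $C$, which gives (1).

For (2), we may assume that $e_1=1$, and we fix $\val\det B$. In type $(1,1)$, the factor multiplying $\Xi'$ is $\eta(\det B)^{n-1}$ times the Jacquet--Rallis factor for the operator $B^{-1}y_2$. In type $(1,-1)$, it is exactly the Jacquet--Rallis factor for $y_2B$. Contraction takes the Fourier transform in $y_2$ to the Fourier transform in these operators, up to the same power of $|\det B|$ on both sides. By local constancy, the contractions are transfers also at the regular orbits where the operator is singular. So (2) is a restatement of (JR2).

In type $(-1,-1)$, the factor multiplying $\Xi'$ is $\eta(\det k(p)_1)\eta(\det y_2)^{n-1}$, with $A=y_1y_2^{-1}$. The substitution in (3) replaces $A$ by $A-1$. It fixes this factor and the grading by $\val\det y_2$, and changes the invariants by the same formulas on both sides. This proves the identity for a dense set of invariants, which suffices by local constancy.
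\end{proof}

\begin{Prop}\label{Prop: two variable}
For all $\phi_1,\phi_2\in\calh$, the functions $\phi_1\otimes\phi_2\otimes\Phi_0$ and $\phi_1'\otimes\phi_2'\otimes\Phi_0'$ match in every type.
\end{Prop}
\begin{proof}
By \eqref{eqn: commute}, the assertion for $(\phi_1,\phi_2)$ in type $(e_1,e_2)$ is equivalent to the assertion for $(\phi_1,\phi_2^\vee)$ in type $(e_1,-e_2)$, and similarly for the first variable. So it is enough to treat type $(1,1)$.

Fix a homogeneous $\phi_1$, and let $\mathcal I$ be the set of $\mathcal S(\phi_2)$ for which the assertion holds. This is a graded subspace, so it is stable under $z\mapsto cz$. Compose inversion with the Fourier transform in both possible orders. By Lemma \ref{Lem: moves}(2) and \eqref{eqn: inversion}--\eqref{eqn: commute}, $\mathcal I$ is stable under multiplication by the homogeneous components of $\gamma(z)$ and of $\gamma(\tau^{1-n}z^{-1})$.

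The extreme components are non-zero multiples of $(z_1\cdots z_n)^{-1}$ and $z_1\cdots z_n$. Moreover,
\[
(-q)^nz_1\cdots z_n\,\gamma(z)=\exp\Bigl(\sum_{i\ge1}\frac{1-q^i}{i}\,(z_1^i+\dots+z_n^i)\Bigr).
\]
So these components generate the algebra of symmetric Laurent polynomials, and $\mathcal I$ is an ideal.

If $\phi_1=\bfun_0$, then $1\in\mathcal I$ by (JR3), restricted to the orbits where $\det A$ is a unit. Hence the assertion holds for every pair $(\bfun_0,\phi)$. By Lemma \ref{Lem: moves}(1), it holds for $(\phi,\bfun_0)$. Thus $1\in\mathcal I$ for every $\phi_1$.
\end{proof}

\subsection{Proof of Theorem \ref{Thm: FL}}
Put $x=C^{-1}$. The two block rows of $\overline n(C)n(b)$ are $(1\ b)$ and $C\cdot(1\ \ x+b)$. Rescale each row to a basis of the integral vectors in its span. The resulting matrix is integral, and its determinant has valuation $h(x+b)+h(b)-\val\det C$. Hence
\begin{equation}\label{eqn: inequality}
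h(x+b)+h(b)\ge\val\det C,
\end{equation}
with equality exactly when $\overline n(C)n(b)\in m(a)G(\calo)$ for some $a$. In that case $|a|=q^{2h(b)}$. For both algebras $\cale$, it follows that
\begin{equation}\label{eqn: unit}
f^\flat(\overline n(C)n(b))=\begin{cases}q^{2t_1h(b)}&\text{if equality holds in \eqref{eqn: inequality},}\\0&\text{otherwise.}\end{cases}
\end{equation}

By Proposition \ref{Prop: two variable} and Lemmas \ref{Lem: sections} and \ref{Lem: moves}(3), the functions of $(x,b,u)$
\[
H_X(x+b)H_Y(b)\Phi_0(u)\qquad\text{and}\qquad c(X)c(Y)H_{\epsilon X}(x+b)H_{\epsilon Y}(b)\Phi'_0(u)
\]
match in type $(-1,-1)$, coefficient by coefficient. Restrict them to $\val\det C=d$. By \eqref{eqn: inequality}, only terms of total degree at least $d$ in $X,Y$ occur, so $c(X)c(Y)$ does not affect the terms of degree $d$. Take these terms and set $X=1$, $Y=q^{2t_1}$. We obtain \eqref{eqn: unit} on the unitary side, and $\epsilon^d=\eta(\det x)^{n-1}$ times \eqref{eqn: unit} on the linear side.

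In other words, the two functions \eqref{eqn: unit}, multiplied by $\Phi_0$ and $\Phi_0'$, match in type $(1,-1)$ as functions of $(C,b,u)$. Parts (2) and (1) of Lemma \ref{Lem: moves} finish the proof.\qed

\section{Test functions with regular support}\label{Section: Howe}
In this section, $E/F$ may be split, and $\pi$ is an irreducible generic representation of $G'(F)=\GL_{2n}(F)$. Order the basis so that the block $g_1$ occupies the odd positions and $g_2$ the even positions. Let $U$ be the upper triangular unipotent subgroup and $Q$ the mirabolic subgroup for this order, and use the Whittaker model for $\psi(\sum x_{i,i+1})$. For $\alpha,\beta\in\{1,\eta\}$, the local Bump--Friedberg integral is
\begin{equation}\label{eqn: local BF}
\int_{(U\cap M')\backslash M'}W(m)\,\Phi({}^te_ng_2)\,\alpha\Bigl(\frac{\det g_1}{\det g_2}\Bigr)\beta(\det g_2)\,|m|^t|\det g_2|^s\,dm .
\end{equation}

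Let $\nu$ be the regular nilpotent matrix with $\tr(\nu x)=\sum x_{i,i+1}$. In block form, $\nu=\left(\begin{smallmatrix}0&J\\1&0\end{smallmatrix}\right)$ with $Je_i=e_{i+1}$. For $k\geq1$, set
\[
K_k=1+\vp^k\mathfrak{gl}_{2n}(\calo),\qquad\psi_k(1+x)=\psi(\vp^{-2k}\tr\nu x).
\]
We call a non-zero $(K_k,\psi_k)$-eigenvector a \emph{Howe vector}. Let $f_k$ be supported on $(1+\nu)K_k$, with
\[
f_k((1+\nu)x)=\vol(K_k)^{-1}\psi_k(x)^{-1}\qquad(x\in K_k).
\]
Let $\Phi_k=\Phi_{k,1}\otimes\Phi_{k,2}$, where $\Phi_{k,1}$ and $\Phi_{k,2}$ are the characteristic functions of $e_1+\vp^k\calo^n$ and $e_n+\vp^k\calo^n$. We call $(f_k,\Phi_k)$ the \textbf{Howe datum}.

\begin{Lem}\label{Lem: Howe}
The following hold for $k$ sufficiently large.
\begin{enumerate}
\item The Howe vectors span a line, and $\pi(f_k)$ is a non-zero multiple of the projection onto it.
\item If $W$ is a Howe vector and $\Phi=\Phi_{k,2}$, then \eqref{eqn: local BF} is non-zero for all $t,s$, and does not depend on $\alpha,\beta$.
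\item The function $f_k$ is supported in $\Omega$, on elements with $C$ invertible, and $\Psi_{f_k}\otimes\Phi_k\in C_c^\infty(\calr'(F))$.
\end{enumerate}
\end{Lem}
\begin{proof}
Let $\delta=\diag(\vp^{-2k(2n-1)},\dots,\vp^{-2k},1)$, and choose $W^0$ with $W^0(1)=1$. For large $k$, the lower triangular part of $\delta K_k\delta^{-1}$ fixes $W^0$. On the upper unipotent part, the conjugate of $\psi_k$ is the Whittaker character. So the projection of $W^0$ to the corresponding eigenspace has value $1$ at the identity, and Howe vectors exist.

Let $W$ be one. The function $\widetilde W(g)=W(\delta g)$ transforms on the left under $U$ by $\psi(\vp^{-2k}\sum x_{i,i+1})$. Suppose that $g\in\GL_j(F)$, with $j<2n$, and that $\widetilde W(g)\neq0$. Translate $g$ on the right by the elements of $U\cap K_k$ in column $j+1$. Comparing the two characters shows that the last row of $g$ is congruent to ${}^te_j$ modulo $\vp^k$. Hence $g\in U\,\GL_{j-1}(F)K_k$. By descending induction, $\widetilde W|_Q$ is supported on $U(K_k\cap Q)$. As restriction to $Q$ is injective on the Whittaker model, the eigenspace is a line and $\widetilde W(1)\neq0$. Finally, $1+\nu$ normalizes $K_k$ and fixes $\psi_k$, so it preserves this line. This proves (1).

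In \eqref{eqn: local BF}, replace $m$ by $\delta m$. The function $\Phi_{k,2}$ confines $m$ to $(Q\cap M')(K_k\cap M')$, and then $\widetilde W$ confines it to $(U\cap M')(K_k\cap M')$. Both $\psi_k$ and the Whittaker character are trivial on $M'$. The characters $\alpha$ and $\beta$ are trivial on $1+\vp^k\calo$ for large $k$, and the entries of $\delta$ are squares. This proves (2).

For (3), note that
\[
1+\nu=\diag(1,1-J)\;\overline n\bigl((1-J)^{-1}\bigr)\,n(J).
\]
So $C\equiv(1-J)^{-1}$ modulo $\vp^k$ on the support of $f_k$. Right equivariance under $N\cap K_k$ forces $\vp^{2k}B\equiv1$ on the support of $\Psi_{f_k}$. The vectors $e_1$ and ${}^te_n$ are cyclic for $(1-J)^{-1}$ modulo $\vp$. Hence $(\vp^{2k}B,C,u)$ is regular throughout the support, and so is $(B,C,u)$.
\end{proof}

\part{A comparison of relative trace formulas}\label{Part 2}
We return to the global setting of the introduction, and apply the definitions of $\Orb_s$ and $\Psi_f$ at all places. Fix a finite split place $v_0$ at which $\psi$ has conductor $\calo_{v_0}$. Let $S$ be a finite set containing $v_0$, the archimedean places and the non-split places that are not good. We enlarge it to contain the places where any of the data are ramified. Let $S_0$ be the set of non-split places in $S$.

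For $\Phi\in\mathcal S(\A_\cale^n)$, put $\theta_\Phi(a)=\sum_{u\in\cale^n}\Phi(a^{-1}u)$. For a real number $\lam>0$, embedded diagonally at the archimedean places, put $\Phi_\lam(u)=\Phi(\lam u)$. For an automorphic function $\Theta$ on $G(\A)$, set
\[
I(\Theta,\Phi;t)=\int_{M(F)\backslash M(\A)}\Theta(a)\,\theta_\Phi(a)\,\chi(a)\,|a|^{t-1}\,da .
\]
Cusp forms decay rapidly on $M(F)\backslash M(\A)$, modulo the center in the linear case; see \cite[Appendix A]{BP2} for this and for the adelic norms $\|\cdot\|$ used below. If $\cale=E$ and $\Theta$ is a cusp form, then Poisson summation and dominated convergence give
\begin{equation}\label{eqn: unitary limit}
\lim_{\lam\to0}|\lam|^{2n}\,I(\Theta,\Phi_\lam;t)=Z(\Theta,t)\int\Phi .
\end{equation}
We begin with the linear analogue of this limit.

\section{Linear periods}\label{Section: linear}
\subsection{The Bump--Friedberg integral}
For $\varphi\in\pi$, $\Phi\in\mathcal S(\A^n)$ and $\alpha,\beta\in\{1,\eta\}$, set
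\[
\mathcal B^{\alpha,\beta}(\varphi,\Phi;t,s)=\int_{M'(F)\backslash M'(\A)}\varphi(m)\sum_{u\neq0}\Phi({}^tug_2)\,\alpha\Bigl(\frac{\det g_1}{\det g_2}\Bigr)\beta(\det g_2)\,|m|^t|\det g_2|^s\,dm .
\]
This converges for $\mathrm{Re}(s)>1$ and continues meromorphically. The integral over the center is a mirabolic Eisenstein series, so that
\begin{equation}\label{eqn: residue}
\Res_{s=1}\mathcal B^{\alpha,1}(\varphi,\Phi;t,s)=\frac{\vol(F^\times\backslash\A^1)}{n}\,Z'(\varphi\otimes\alpha,t)\int\Phi .
\end{equation}

We recall the following facts \cite{BF,LXZ2}. For factorizable data, $\mathcal B^{\alpha,\beta}$ is the product of the integrals \eqref{eqn: local BF}. The unramified factors are
\[
L(\tfrac12+t,\pi_v\otimes\alpha_v)\,L(s,\pi_v,\wedge^2\otimes\beta_v).
\]
By the bounds on the exponents of generic unitary representations, the local integrals converge for $\mathrm{Re}(t)\ge0$ and $\mathrm{Re}(s)\ge1$, as in \cite{JS}. At any such point they are non-zero for suitable data: take $W|_Q$ compactly supported modulo $U$, and $\Phi$ concentrated near $e_n$.

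Hence, for $\mathrm{Re}(t)\ge0$ and a non-zero constant $c$,
\begin{equation}\label{eqn: Euler}
Z'(\varphi,t)=c\;L^S(\tfrac12+t,\pi)\,\Res_{s=1}L^S(s,\pi,\wedge^2)\prod_{v\in S}\ell_v(W_v,t).
\end{equation}
Here $\ell_v(W,t)$ is the integral \eqref{eqn: local BF} with $\alpha=\beta=1$ and $s=1$, divided by $\int\Phi_v$. By \eqref{eqn: residue} for large $t$ and analytic continuation, it is independent of $\Phi_v$. It is a non-zero functional, equivariant under $M'(F_v)$. At a finite place where $\psi$ has conductor $\calo_v$, it does not vanish on Howe vectors.

Since $\pi\not\cong\pi\otimes\eta$, the function $L^S(s,\pi,\wedge^2\otimes\eta)$ is holomorphic and non-zero at $s=1$ \cite{Sha}. Thus $r\neq0$.

\subsection{The limit}
Call $\varphi\in\pi$ \emph{standard} if it is spherical outside $S$ and is a Howe vector at $S_0\cup\{v_0\}$. We allow $\psi$ to be replaced by $\overline\psi$ here. Call $\Phi'=\Phi_1\otimes\Phi_2$ standard if it equals $\Phi'_0$ outside $S$ and $\Phi_k$ at $S_0\cup\{v_0\}$, with the same $k$.

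\begin{Prop}\label{Prop: limit}
Let $\varphi$ and $\Phi'$ be standard. Then $Z'(\varphi\otimes\eta,t)=\rho(t)Z'(\varphi,t)$. If $\mathrm{Re}(t)$ is large and $\Theta$ is either $\varphi$ or $\varphi\otimes\eta$, then
\[
\lim_{\lam\to0}|\lam|^{2n}\,I(\Theta,\Phi'_\lam;t)=r\,(1+\rho(t))\,Z'(\varphi,t)\int\Phi' .
\]
\end{Prop}
\begin{proof}
The factors of $\mathcal B^{\alpha,\beta}(\varphi,\Phi_2;t,s)$ at $S$ do not depend on $\alpha,\beta$. This is trivial at split places, and is Lemma \ref{Lem: Howe}(2) at $S_0$. Together with \eqref{eqn: residue}, this proves the first claim. It also shows that $\mathcal B^{\alpha,\eta}$ is holomorphic at $s=1$, with
\begin{equation}\label{eqn: values}
\mathcal B^{1,\eta}(\varphi,\Phi_2;t,1)=r\,Z'(\varphi,t)\int\Phi_2,\qquad
\mathcal B^{\eta,\eta}(\varphi,\Phi_2;t,1)=\rho(t)\,r\,Z'(\varphi,t)\int\Phi_2 .
\end{equation}

We have $\Theta\chi=\varphi\cdot\eta(\det g_i)$ on $M'(\A)$, for $i=1$ or $i=2$. The two choices of $\Theta$ exchange the two values of $i$. Write $\theta_{\Phi'}(a)=\theta_{\Phi_1}(a_1)\theta_{\Phi_2}(a_2)$, and note that $\Phi_1(0)=\Phi_2(0)=0$.

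Consider first the region $|\det a_1|\ge|\det a_2|$. Write $a=(zb_1,z^{-1}b_2)$, with $z\ge1$ real and $|\det b_1|=|\det b_2|$. Poisson summation gives, for each $j$ and some $j'$,
\[
\theta_{\Phi_{1,\lam}}(a_1)=|\lam|^{-n}|\det a_1|\int\Phi_1+O\bigl(|\lam/z|^{j}\|b\|^{j'}\bigr),\qquad
\theta_{\Phi_{2,\lam}}(a_2)=O\bigl(|\lam z|^{-n}\|b\|^{j'}\bigr).
\]
As $\varphi$ decays rapidly in $b$, the error term contributes nothing to the limit. In the main term, translate $a$ by the central element $(\lam^{-1},\lam)$. After multiplication by $|\lam|^{2n}$, it becomes $\int\Phi_1$ times
\[
\int_{|\det a_1|\ge|\lam|^{2n}|\det a_2|}\varphi(m)\,\eta(\det g_i)\,\theta_{\Phi_2}(a_2)\,|m|^t|\det g_2|\,dm .
\]
This is a truncation of $\mathcal B^{\alpha,\eta}(\varphi,\Phi_2;t,1)$, where $\alpha=\eta$ if $i=1$ and $\alpha=1$ if $i=2$. Apply Poisson summation to $\theta_{\Phi_2}$ where $|\det a_1|<|\det a_2|$. The zero term contributes a multiple of the residue of $\mathcal B^{\alpha,\eta}$ at $s=1$, which vanishes. The other terms converge, as $\lam\to0$, to the value of the analytic continuation at $s=1$.

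For the other region, use the automorphism $\iota(g)=w\,{}^tg^{-1}w^{-1}$, where $w$ is antidiagonal with alternating signs for the order of Section \ref{Section: Howe}. It preserves $\pi$, $M'$, $|m|$ and $(K_k,\psi_k)$. It exchanges the two blocks, and takes $\Phi_{k,1}$ to $\Phi_{k,2}$ for the appropriate sign of $w$. So $\varphi\circ\iota$ is standard and has the same periods $Z'$, and the second region gives the other value of $\alpha$. The proposition now follows from \eqref{eqn: values}.
\end{proof}

\section{The comparison}
\subsection{The geometric expansion}
Fix $t_1$. For a Schwartz function $f$ on $G(\A)$, define $f^\flat$ and $\Psi_f$ by \eqref{eqn: Psi}, and put
\[
\Theta_f(g)=\sum_{\gamma\in M(F)\backslash G(F)}f^\flat(\gamma g).
\]
This is the period of the automorphic kernel of $f$ in its first variable, against $|m|^{t_1}$.

\begin{Prop}\label{Prop: geometric}
Suppose that $f$ and $\Phi$ are factorizable and that $(f_{v_0},\Phi_{v_0})$ is a Howe datum. Let $\mathrm{Re}(t_2)$ be larger than a constant depending only on $n$, $E/F$ and $t_1$. Then
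\[
I(\Theta_f,\Phi;t_2)=\sum_{x\in\cala(F)}\prod_v\Orb_s(\Psi_{f_v}\otimes\Phi_v,p_x),\qquad s=t_1+t_2+n-1,
\]
where $p_x\in\calr(F)$ has invariants $x$. The sum and the integrals converge absolutely.
\end{Prop}
\begin{proof}
By Lemma \ref{Lem: Howe}(3), only the cosets of $\overline n(C)n(b)$ with $C\in\sX(F)$ and $b\in\sH(F)$ contribute to $\Theta_f(a)$. We have
\[
f^\flat(\overline n(C)n(b)m(a))=|a|^{t_1}f^\flat\bigl(\overline n(a^*Ca)\,n(a^{-1}b(a^*)^{-1})\bigr).
\]
Apply Poisson summation in $b$, and use Lemma \ref{Lem: Howe}(3) again. This gives
\[
\Theta_f(a)\theta_\Phi(a)=|a|^{t_1+n}\sum_{p\in\calr(F)}(\Psi_f\otimes\Phi)(p\cdot a).
\]
The formula follows by unfolding, using \eqref{eqn: section} and the product formulas for $\omega(p)$ and $|\det B|$.

It remains to check convergence. The map $g\mapsto g^{-1}\diag(1,-1)g$ is a closed embedding of $M\backslash G$. Two blocks of the image of $\overline n(C)n(b)$ are $-2C$ and $-1-2Cb$. So $f^\flat(\overline n(C)n(b))$ and its derivatives in $b$ decrease rapidly in $(C,Cb)$, up to a fixed power of $|\det C|^{-1}$ which comes from the character $|m|^{t_1}$. At almost all places, this is visible in \eqref{eqn: unit}, and the function is invariant under integral translations of $b$. Taking the Fourier transform in $b$, we obtain, for a fixed $c$ and all $j$,
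\[
|(\Psi_f\otimes\Phi)(B,C,u)|\ll_j|\det C|^{-c}\,\|(B,C,u)\|^{-j}.
\]
The norm here is that of the vector space $\sH\times\sH\times\cale^n$.

The open subset $\calr$ of this space is the non-vanishing locus of a polynomial $D$ which transforms by a power of $\det(a^*a)$. For rational $p$, the idele $D(p\cdot a)$ has absolute value a power of $|a|$. For any idele $y$ we have $\|y^{-1}\|=\|y\|/|y|$. Hence \eqref{eqn: section} gives, for the points with $k(p_x)=1$ and a fixed $c'$,
\[
\|a\|\,\|x\|\ll\bigl(\|p_x\cdot a\|\max(|a|,|a|^{-1})\bigr)^{c'}.
\]
Also $|a|=|\det(a^*Ca)|\ll\|p_x\cdot a\|^{c'}$. So for any fixed $j$ and all large $\mathrm{Re}(s)$, the integrand is $O(\|a\|^{-j}\|x\|^{-j})$. This is summable and integrable for a suitable $j$.
\end{proof}

\subsection{Isolation of the cuspidal spectrum}
Define the cusp forms
\[
\Theta_f^\Pi=\sum_\varphi Z(R(f)\varphi,t_1)\,\overline\varphi,\qquad
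\Theta_{f'}^{\pi}=\sum_{\varphi}Z'(R(f')\varphi,t_1)\,\overline\varphi,
\]
with the bases used for $J_\Pi$ and $J'_\pi$. Thus $Z(\Theta_f^\Pi,t_2)=J_\Pi(f;t_1,t_2)$, and similarly for $\pi$.

We recall \cite[Theorem 3.19]{BPLZZ}. Fix a level, and let $T$ be the set of split places outside $S$. Consider an infinitesimal character together with Satake parameters at $T$. Suppose that no cuspidal datum on a proper Levi subgroup has these parameters at almost all places of $T$. Then there is a multiplier $\mu$, acting only at $T$ and at the archimedean places, which is the identity on representations with these data, and such that $R(\mu\star f)$ has image in the cusp forms with these data for every Schwartz function $f$ of the given level.

We apply this to the data defined by $\pi$, on both $G$ and $G'$. By Ramakrishnan \cite{Ram}, an isobaric representation over $E$ is determined by its components at almost all split places. Base change exists for $\GL_{2n}$ and for quasi-split unitary groups \cite{Mok}, and $\Pi$ is cuspidal. So the hypothesis holds on both groups. The cuspidal representations that remain are $\pi$ and $\pi\otimes\eta$ on $G'$, and those with base change $\Pi$ on $G$. By \cite{Mok}, the latter satisfy $\sigma_v\cong\pi_v$ at every split place.

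The two groups agree at $T$ and at infinity, so the product of the two multipliers acts on both. Calling it $\mu$, we obtain
\begin{equation}\label{eqn: isolate}
\Theta_{\mu\star f}=\Theta_f^\Pi,\qquad\Theta_{\mu\star f'}=\Theta_{f'}^\pi+\Theta_{f'}^{\pi\otimes\eta}.
\end{equation}

\begin{Prop}\label{Prop: comparison}
Let $t_2$ and $s$ be as in Proposition \ref{Prop: geometric}. Suppose that the data $f\otimes\Phi$ and $f'\otimes\Phi'$, or finite sums of such, satisfy the following conditions:
\begin{enumerate}
\item they agree at the split places, are unramified outside $S$, and are a Howe datum at $v_0$;
\item at each $v\in S_0$, the functions $\Psi_{f_v}\otimes\Phi_v$ and $\Psi_{f'_v}\otimes\Phi'_v$ have the same $\Orb_s$.
\end{enumerate}
Then, for every $\lam>0$,
\[
I(\Theta_f^\Pi,\Phi_\lam;t_2)=I(\Theta_{f'}^\pi+\Theta_{f'}^{\pi\otimes\eta},\Phi'_\lam;t_2).
\]
\end{Prop}
\begin{proof}
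The multiplier and the dilation change the data only at split places other than $v_0$, and in the same way on both sides. The orbital integrals at the non-split places outside $S$ agree by Theorem \ref{Thm: FL}. Now apply Proposition \ref{Prop: geometric} and \eqref{eqn: isolate}.
\end{proof}

Suppose that $f'\otimes\Phi'$ is a Howe datum at every place of $S_0\cup\{v_0\}$, and that $\Phi'$ is standard. Then the vectors $R(f')\varphi$ and $\Theta^\pi_{f'}$ are standard or zero. Since $\eta\circ\det$ is trivial on the support of $f'$, Proposition \ref{Prop: limit} gives $\Theta_{f'}^{\pi\otimes\eta}=\rho(t_1)\,\Theta^\pi_{f'}\otimes\eta$, provided that $\rho$ has no pole at $t_1$. Let $\lam\to0$ in Proposition \ref{Prop: comparison}. By \eqref{eqn: unitary limit} and Proposition \ref{Prop: limit}, we obtain
\begin{equation}\label{eqn: key}
\lim_{\lam\to0}|\lam|^{2n}I(\Theta_f^\Pi,\Phi_\lam;t_2)=r\,(1+\rho(t_1))(1+\rho(t_2))\,J'_\pi(f';t_1,t_2)\int\Phi',
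\end{equation}
and the left-hand side is $J_\Pi(f;t_1,t_2)\int\Phi$. For a finite sum of data, it is the sum of these terms.

\section{Proofs of the main theorems}
\subsection{From $L$-values to periods}
Assume condition (1) of Theorem \ref{Thm: main}. The representation $\pi\otimes\eta$ is also of symplectic type, so we may suppose that $L(\frac12,\pi)\neq0$. Both central values are non-negative by Lapid and Rallis \cite{LR}, and the local factors are finite and positive at $\frac12$. Hence $1+\rho(0)>0$.

Take $t_1=0$, and take $t_2$ real and so large that $1+\rho(t_2)\neq0$ and Proposition \ref{Prop: geometric} applies. Use Howe data for $f'\otimes\Phi'$ at $S_0\cup\{v_0\}$. By \eqref{eqn: Euler}, neither $Z'(\cdot,0)$ nor $Z'(\cdot,t_2)$ vanishes identically on the standard vectors. By Lemma \ref{Lem: Howe}(1) and irreducibility, we can choose $f'$ at the other places of $S$ so that $J'_\pi(f';0,t_2)\neq0$. Choose $\Phi'$ standard with $\int\Phi'\neq0$.

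Lemmas \ref{Lem: Howe}(3) and \ref{Lem: transfer}(2) provide unitary data satisfying the conditions of Proposition \ref{Prop: comparison}. The right-hand side of \eqref{eqn: key} is non-zero, so $\Theta_f^\Pi\neq0$ for some $f$. Thus $Z(\cdot,0)$ is non-zero on a cuspidal representation with base change $\Pi$. This is condition (2).

\subsection{From periods to $L$-values}
Assume condition (2), and suppose that both central values vanish. Take $t_1=0$. By \eqref{eqn: Euler},
\begin{equation}\label{eqn: vanish}
\Theta^\pi_{f'}=\Theta^{\pi\otimes\eta}_{f'}=0\qquad\text{for all }f'.
\end{equation}

By the uniqueness of linear periods \cite{JR}, the functional $Z(\cdot,0)$ on $\sigma$ is the tensor product of $\ell_{v_0}(\cdot,0)$ and a functional at the other places. So there is $\varphi_0\in\sigma$ with $Z(\varphi_0,0)\neq0$ which is a Howe vector at $v_0$. Enlarge $S$ so that $\varphi_0$ is spherical outside $S$, and choose $f$ as follows.
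\begin{itemize}
\item At $v_0$, take $f_k$.
\item At the other finite places of $S$, take the idempotent of a principal congruence subgroup fixing $\varphi_0$. Its support lies in $\Omega$.
\item At infinity, take $f_1*f_1^*$, where $f_1$ is close to the Dirac measure.
\end{itemize}
All the representations in $J_\Pi$ have the same component at $v_0$. So by Lemma \ref{Lem: Howe}(1), $J_\Pi(f;0,0)$ is a non-zero constant times a sum of squares of absolute values of periods, and these do not all vanish. Therefore
\begin{equation}\label{eqn: positive}
J_\Pi(f;0,0)\neq0 .
\end{equation}
Choose $\Phi$ with $\int\Phi\neq0$, equal to $\Phi_k$ at $v_0$ and to $\Phi_0$ outside $S$.

At $v\in S_0$, the function $\Psi_{f_v}$ lies in $C_c^\infty(\sH\times\sH)$. Convolving $f_v$ on the right with a test function on $N(F_v)$ multiplies $\Psi_{f_v}$ by a test function of $B$, which may be chosen arbitrarily. So for each $d\in\zz^{S_0}$ there is a finite linear combination $f_d$ of right translates of $f$ such that $\Psi_{f_d}$ is the restriction of $\Psi_f$ to the set where $\val_v\det B=d_v$ for all $v\in S_0$.

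By Lemma \ref{Lem: transfer}(1), the datum $f_d\otimes\Phi$ has a linear transfer at $S_0$. Proposition \ref{Prop: comparison} and \eqref{eqn: vanish} then give
\[
I(\Theta^\Pi_{f_d},\Phi_\lam;t_2)=0
\]
for all $d$, all $\lam$, and all $t_2$ with large real part.

Now fix one multiplier $\mu$ with $\Theta_{\mu\star f}=\Theta_f^\Pi$. It commutes with translations at $S_0$, so $\Theta_{\mu\star f_d}=\Theta^\Pi_{f_d}$ for every $d$. The absolute convergence in Proposition \ref{Prop: geometric}, applied to $\mu\star f$, allows us to sum over $d$:
\[
I(\Theta_f^\Pi,\Phi_\lam;t_2)=\sum_dI(\Theta^\Pi_{f_d},\Phi_\lam;t_2)=0.
\]
By \eqref{eqn: unitary limit}, $J_\Pi(f;0,t_2)=0$ when $\mathrm{Re}(t_2)$ is large. This function of $t_2$ is entire, so we contradict \eqref{eqn: positive}. The proof of Theorem \ref{Thm: main} is complete.\qed

\subsection{Proof of Theorem \ref{Thm: formula}}
Here $S_0$ is empty, and we may assume that $v_0\in S$. Take $\Phi$ and $\Phi'$ equal at the split places and unramified elsewhere, with $\Phi'$ standard and $\int\Phi'\neq0$. Then $\int\Phi=\int\Phi'$. So \eqref{eqn: key} is the desired identity when $f_{v_0}=f_k$ and $t_1,t_2$ have large real parts.

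For generic $t$, the space of functionals on $\pi_{v_0}$ which transform under $M'(F_{v_0})$ by $|m|^{-t}$ has dimension at most one \cite{CS}. It is therefore spanned by $\ell_{v_0}(\cdot,t)$. Hence, for generic $t_1,t_2$, both sides of the identity are multiples of one and the same distribution in $f_{v_0}$, namely the local relative character built from $\ell_{v_0}(\cdot,t_1)$ and $\ell_{v_0}(\cdot,t_2)$. By Lemma \ref{Lem: Howe}, this distribution is non-zero on $f_k$. So the identity holds for all $f_{v_0}$, and it extends to all $t_1,t_2$ by analytic continuation.\qed

\begin{thebibliography}{BPLZZ}

\bibitem[BP1]{BP1} R. Beuzart-Plessis, \emph{A new proof of the Jacquet--Rallis fundamental lemma}, Duke Math. J. 170 (2021).

\bibitem[BP2]{BP2} R. Beuzart-Plessis, \emph{Comparison of local relative characters and the Ichino--Ikeda conjecture for unitary groups}, J. Inst. Math. Jussieu 20 (2021).

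\bibitem[BPLZZ]{BPLZZ} R. Beuzart-Plessis, Y. Liu, W. Zhang and X. Zhu, \emph{Isolation of the cuspidal spectrum, with applications to the Gan--Gross--Prasad conjecture}, Ann. of Math. 194 (2021).

\bibitem[BF]{BF} D. Bump and S. Friedberg, \emph{The exterior square automorphic $L$-functions on $\GL(n)$}, Israel Math. Conf. Proc. 3 (1990).

\bibitem[Cha]{Cha} P.-H. Chaudouard, \emph{On relative trace formulae: the case of Jacquet--Rallis}, Acta Math. Vietnam. 44 (2019).

\bibitem[CG]{CG} R. Chen and W. T. Gan, \emph{Unitary Friedberg--Jacquet periods}, preprint, 2021.

\bibitem[CS]{CS} F. Chen and B. Sun, \emph{Uniqueness of twisted linear periods and twisted Shalika periods}, Sci. China Math. 63 (2020).

\bibitem[FJ]{FJ} S. Friedberg and H. Jacquet, \emph{Linear periods}, J. Reine Angew. Math. 443 (1993).

\bibitem[HL]{HL} T. Hameister and S. Leslie, \emph{Relative Hitchin fibrations and endoscopy for unitary Friedberg--Jacquet varieties}, arXiv:2610.30366.

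\bibitem[Hir98]{Hir98} Y. Hironaka, \emph{Local zeta functions on Hermitian forms and its application to local densities}, J. Number Theory 71 (1998).

\bibitem[Hir99]{Hir99} Y. Hironaka, \emph{Spherical functions and local densities on Hermitian forms}, J. Math. Soc. Japan 51 (1999).

\bibitem[Jac]{Jac} H. Jacquet, \emph{Smooth transfer of Kloosterman integrals}, Duke Math. J. 120 (2003).

\bibitem[JR]{JR} H. Jacquet and S. Rallis, \emph{Uniqueness of linear periods}, Compositio Math. 102 (1996).

\bibitem[JS]{JS} H. Jacquet and J. Shalika, \emph{Exterior square $L$-functions}, in Automorphic forms, Shimura varieties, and $L$-functions II, Academic Press, 1990.

\bibitem[LR]{LR} E. Lapid and S. Rallis, \emph{On the nonnegativity of $L(\frac12,\pi)$ for $\mathrm{SO}_{2n+1}$}, Ann. of Math. 157 (2003).

\bibitem[Les]{Les} S. Leslie, \emph{The endoscopic fundamental lemma for unitary Friedberg--Jacquet periods}, Ann. of Math. 201 (2025).

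\bibitem[LXZ1]{LXZ1} S. Leslie, J. Xiao and W. Zhang, \emph{Unitary Friedberg--Jacquet periods and their twists: Fundamental lemmas}, arXiv:2503.09500.

\bibitem[LXZ2]{LXZ2} S. Leslie, J. Xiao and W. Zhang, \emph{Unitary Friedberg--Jacquet periods and their twists: Relative trace formulas}, arXiv:2503.09664.

\bibitem[Mac]{Mac} I. G. Macdonald, \emph{Symmetric functions and Hall polynomials}, 2nd ed., Oxford University Press, 1995.

\bibitem[MW]{MW} Z. Mao and C. Wan, \emph{A local Fourier-transform proof of Offen's spherical transfer theorem}, arXiv:2610.40819.

\bibitem[Mok]{Mok} C. P. Mok, \emph{Endoscopic classification of representations of quasi-split unitary groups}, Mem. Amer. Math. Soc. 235 (2015).

\bibitem[Off]{Off} O. Offen, \emph{Unitary periods and Jacquet's relative trace formula}, Contemp. Math. 488 (2009).

\bibitem[PWZ]{PWZ} A. Pollack, C. Wan and M. Zydor, \emph{On the residue method for period integrals}, Duke Math. J. 170 (2021).

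\bibitem[Ram]{Ram} D. Ramakrishnan, \emph{A mild Tchebotarev theorem for $\GL(n)$}, J. Number Theory 146 (2015).

\bibitem[Rod]{Rod} F. Rodier, \emph{Mod\`ele de Whittaker et caract\`eres de repr\'esentations}, Lecture Notes in Math. 466, Springer, 1975.

\bibitem[Sha]{Sha} F. Shahidi, \emph{On non-vanishing of twisted symmetric and exterior square $L$-functions for $\GL(n)$}, Pacific J. Math. 181 (1997).

\bibitem[Xiao]{Xiao} J. Xiao, \emph{Endoscopic transfer for unitary Lie algebras}, preprint, 2018.

\bibitem[Yun]{Yun} Z. Yun, \emph{The fundamental lemma of Jacquet and Rallis}, with an appendix by J. Gordon, Duke Math. J. 156 (2011).

\bibitem[Zha]{Zha} W. Zhang, \emph{Fourier transform and the global Gan--Gross--Prasad conjecture for unitary groups}, Ann. of Math. 180 (2014).

\end{thebibliography}
\end{document}
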